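# Counterexamples to Orlov's conjecture on fully faithful functors and motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov conjectured in 2005 that a fully faithful functor $D^b(X)\to D^b(Y)$ makes a Tate twist of the rational motive of $X$ a direct summand of the motive of $Y$. We disprove this, already for curves and at the level of Betti numbers. The derived category of a genus three curve embeds in that of a smooth projective rational variety whose odd Betti numbers are all at most $4$. Our starting point is Abuaf's signature theorem on Hochschild homology. Fully faithful functors are isometries for his Hermitian forms. We prove a converse: a $K$-theoretic isometry yields a fully faithful functor after finitely many exceptional objects are added to the target.

## 1. Introduction

Write $M(X)$ for the motive with rational coefficients of a smooth projective variety $X$.

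**Conjecture** (Orlov [O2, Conjecture 2]). *If there is a fully faithful functor $D^b(X)\to D^b(Y)$, then $M(X)(c)[2c]$ is a direct summand of $M(Y)$ for some integer $c$.*

Over $\mathbb C$ this predicts
$$b_j(X)\le b_{j+2c}(Y)\quad\text{for all }j. \tag{1}$$

### Previous results

Orlov [O2] proved that $M(X)$ is a summand of $\bigoplus_{i=-\dim Y}^{\dim X}M(Y)(i)[2i]$. He also proved the conjecture when $X$, $Y$ and the support of the Fourier–Mukai kernel have the same dimension. Bernardara and Bolognesi studied embeddings of curves into threefolds. For example, if $X$ is a curve and $Y$ is a standard conic bundle over a rational surface, a twist of $h^1(X)$ is a summand of the motive of $Y$; see [BB].

Later progress concerns equivalences [ACV, MSY, L, A1, A2]. Konovalov [K, Example 8.14] observes that the noncommutative motive alone does not determine the Hodge numbers. To our knowledge, no counterexample to the conjecture or to (1) was known.

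### New results

**Theorem A.** *Let $s\in\mathbb C$ be transcendental, and consider the plane curves*
$$C:\ x^4+y^4+z^4+s(x^2y^2+y^2z^2+z^2x^2)=0,\qquad E:\ x^3+y^3+z^3+sxyz=0.$$
*Put $X_n=E\times(\mathbb P^1)^n$. In each of the following cases there are a smooth projective rational complex variety $Y$ with the stated property and a fully faithful functor $D^b(X)\to D^b(Y)$.*

1. *$X=C$, and $b_j(Y)\le4$ for all odd $j$.*
2. *$X=X_n$ with $n$ arbitrary, and $b_j(Y)\le2$ for all odd $j$.*
3. *$X=X_n$ with $n$ arbitrary, and $b_j(Y)=0$ for all odd $j\ne\dim Y\pm1$.*

We have $b_1(C)=6$ and $b_{2j+1}(X_n)=2\binom nj$. So part 1 disproves the conjecture in the smallest possible dimension of $X$. Parts 2 and 3 disprove it for each $n\geq2$.

They also rule out natural weakenings. Suppose that $M(X_n)$ is a summand of $\bigoplus_{i=1}^rM(Y)(c_i)[2c_i]$. In part 2 this forces $r\ge\binom n{\lfloor n/2\rfloor}$. In part 3 it forces the $c_i$ to take at least $(n+1)/2$ distinct values. Part 3 is sharp: two degrees cannot be replaced by one (Proposition 2.1).

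Theorem A follows from two general results. Call a dg category *saturated* if it is smooth, proper, pretriangulated and idempotent complete. For such a category $\mathcal A$, let $R(\mathcal A)$ be the Grothendieck ring of its endofunctors under composition. Let $\Theta(\mathcal A)$ be the two-sided ideal spanned by the classes of the functors
$$\theta_{a,b}=\operatorname{RHom}(a,-)\otimes b .$$
For $\mathcal A=D^b(X)$, these are $K_0(X\times X)$ and the image of $K_0(X)\otimes K_0(X)$. We write $\equiv$ for congruence modulo $\Theta(\mathcal A)$, and $F^L,F^R$ for the adjoints of $F$.

A functor $F:\mathcal A\to\mathcal C$ is a **stable isometry** if $[F^LF]\equiv1$. A **stabilization** of $\mathcal C$ is a saturated category with a semiorthogonal decomposition $\langle e_r,\dots,e_1,\mathcal C\rangle$, where the $e_i$ are exceptional.

**Theorem B.** *Let $\mathcal A,\mathcal C$ be saturated categories over a field. Then $\mathcal A$ embeds fully faithfully in a stabilization of $\mathcal C$ if and only if there is a stable isometry $\mathcal A\to\mathcal C$.*

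Now let $k=\overline{\mathbb Q}$ and $K=k(s)$. Let $\mathbb L$ be the class of the affine line in the Grothendieck ring of varieties. A smooth projective $k$-variety $P$ is *of Tate type* if it is rational and $[P]\in\mathbb Z[\mathbb L]$. A **Tate fibre** is the generic fibre of a surjection $P\to\mathbb P^1_k$ with $P$ of Tate type. It is smooth and projective over $K$.

**Theorem C.** *Let $Z$ be a Tate fibre. Every stabilization of $D^b(Z)$ embeds fully faithfully in $D^b(Y)$ for a smooth projective rational $K$-variety $Y$ with $[Y]-\mathbb L^c[Z]\in\mathbb Z[\mathbb L]$ for some $c$. In particular,*
$$b_{j+2c}(Y)=b_j(Z)\quad\text{for all odd }j\in\mathbb Z.$$

As a by-product, we show that a saturated category embeds in the derived category of a smooth projective variety as soon as its integral noncommutative motive is a summand of that of such a variety (Corollary 5.4).

Our examples have $\dim Y>\dim X$, and we give no bound on $\dim Y$. They do not decide Orlov's separate conjecture on equivalences [O2, Conjecture 1].

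### Sources of the ideas

The idea of comparing cohomological degrees through Hermitian forms on Hochschild homology is Abuaf's [A1]. Theorem B is a relative version of Efimov's theorem on the Wall finiteness obstruction for dg categories [E], which covers $\mathcal C=0$. The passage through finite cell algebras follows his strategy, and we use Mather's mapping torus trick [M]. We prove the relative statement in full. Theorem C refines Orlov's realization of glued categories [O4] and uses his form of the Cayley trick [O3]. The new point there is that the cohomology of $Z$ occurs only once in $Y$.

## 2. What the signature detects

Let $X$ be a smooth projective complex variety of dimension $n$, and put $V_\ell(X)=\bigoplus_{p-q=\ell}H^{p,q}(X)$. Set $u^\vee=i^ju$ for $u\in H^j(X,\mathbb C)$. Let $\mathcal H_\ell$ be the Hermitian part of the pairing
$$(u,v)\longmapsto\int_Xu^\vee\,\overline v\,\operatorname{td}(X)$$
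on $V_\ell(X)$. Abuaf [A1, Theorem 1] proves that $\mathcal H_\ell$ is nondegenerate when $\ell\equiv n\pmod 2$. Its positive index is then the sum of the $h^{p,q}$ with $p-q=\ell$ and $q+n(n-1)/2$ even. The other $h^{p,q}$ with $p-q=\ell$ sum to its negative index.

**Proposition 2.1.** *A fully faithful functor $\Phi:D^b(X)\to D^b(Y)$ induces injective isometries $V_\ell(X)\to V_\ell(Y)$. Consequently:*

1. *If $\dim Y=n+2c$ and $\ell\equiv n\pmod2$, then for each $\epsilon\in\mathbb Z/2$,*
$$\sum_{p-q=\ell,\ q\equiv\epsilon}h^{p,q}(X)\ \le\sum_{p-q=\ell,\ q\equiv\epsilon+c}h^{p,q}(Y).$$
2. *If $Y$ has nonzero odd cohomology in at most one degree, then so does $X$.*

*Proof.* The functor has a kernel $\mathcal P$. Put $\Phi^H(u)=p_{Y*}(p_X^*(u\operatorname{td}X)\operatorname{ch}\mathcal P)$. This map preserves $p-q$ and commutes with conjugation. The kernel of $\Phi^R$ is $\mathcal P^\vee\otimes\omega_X[n]$. We have $(p_{Y*}w)^\vee=(-1)^np_{Y*}(w^\vee)$ and $\operatorname{td}(X)^\vee=\operatorname{ch}(\omega_X)\operatorname{td}(X)$. As in [C] and [A1], the projection formula gives
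$$\int_Y\Phi^H(u)^\vee\,v\operatorname{td}(Y)=\int_Xu^\vee\,(\Phi^R)^H(v)\operatorname{td}(X).$$
Since $(\Phi^R)^H\Phi^H=\mathrm{id}$, the map $\Phi^H$ is an injective isometry. Comparing indices proves part 1.

In part 2 we may assume that $Y$ has some odd cohomology. By Poincaré duality it lies in degree $\dim Y$. For odd $\ell$, the form on $V_\ell(Y)$ is therefore definite, and so is the form on $V_\ell(X)$. Classes of degree greater than $n$ are isotropic. Thus $X$ has no odd cohomology above degree $n$, and by duality none below. ∎

The signature detects cohomological degrees only modulo $4$. For example, both indices on $V_1(E\times\mathbb P^{2m})$ grow with $m$, although each Hodge summand has dimension one. This suggests mapping one large cohomology group isometrically into many small ones. Theorems B and C turn such isometries into embeddings.

## 3. Proof of Theorem B

In this section $K$ is any field. Functors between dg categories are quasi-functors, and all geometric functors are derived. Functors between derived categories of smooth projective varieties are then Fourier–Mukai functors [To]. We use four standard facts.

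* **(F1)** A saturated category is $\operatorname{Perf}A$, where $A$ is the smooth proper dg algebra of endomorphisms of any classical generator. Its endofunctors are the perfect $A$-bimodules. Modules with finite-dimensional cohomology are perfect, and functors between saturated categories have both adjoints [TV, §2].
* **(F2)** A smooth proper dg algebra is a compact object of the $\infty$-category of dg algebras [TV, Corollaries 2.12 and 2.13].
* **(F3)** A proper category with a semiorthogonal decomposition into saturated categories is saturated [LS, O4].
* **(F4)** A perfect module over a dg algebra with class zero in $K_0$ is quasi-isomorphic to a finitely generated semi-free module. This is Thomason's classification of dense subcategories [Th, Theorem 2.1].

### 3.1. Finite cell extensions

A *cell extension* $B\langle U\rangle$ of a dg algebra $B$ is obtained by freely adjoining a well-ordered basis of a graded vector space $U$. The differential of each generator must involve only $B$ and earlier generators. The extension is *finite* if $\dim U<\infty$.

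For one generator $t$, filter $B\langle t\rangle$ by the number of occurrences of $t$. The graded pieces are shifts of tensor powers of $B$ over $K$. It follows that cell extensions are homotopically flat as $B$-modules, and that attaching corresponding cells preserves quasi-isomorphisms.

**Proposition 3.1.** *Let $B\to A$ be a morphism of smooth proper dg algebras, with $B$ cofibrant. Suppose that $[A\otimes^{\mathbf L}_BA]=[A]$ in the Grothendieck group of perfect $A$-bimodules. Then $A$ is quasi-isomorphic, under $B$, to a finite cell extension of $B$.*

*Proof.* Work in the $\infty$-category of dg algebras under $B$. Call an object *finite* if it is equivalent to a finite cell extension of $B$. A finite cell extension of a finite object is finite, because each attaching cycle lifts, up to a boundary, along a quasi-isomorphism. We may assume that $A=B\langle U\rangle$ is a cell extension.

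*Step 1: $A$ is a retract of a finite object.* The space $\operatorname{Map}_B(A,-)$ is a homotopy fibre of $\operatorname{Map}(A,-)\to\operatorname{Map}(B,-)$. By (F2), it commutes with filtered colimits. The algebra $A$ is the filtered union of its finite cell subextensions. Hence there are a finite cell extension $A_0$ and maps $f:A\to A_0$, $g:A_0\to A$ under $B$ with $gf\simeq\mathrm{id}$. Since $A$ is cofibrant, we may take these maps to be strict.

*Step 2: mapping tori.* For an endomorphism $u$ of a cell extension $N=B\langle W\rangle$, let $\operatorname{MT}(u)$ be the homotopy coequalizer of $\mathrm{id}$ and $u$. It has the model
$$\operatorname{MT}(u)=N\langle\overline W\rangle,\qquad |\bar x|=|x|-1,\qquad d\bar x=x-u(x)-\partial(dx). \tag{2}$$
Here $\partial B=0$, $\partial x=\bar x$, and $\partial(ab)=\partial(a)u(b)+(-1)^{|a|}a\,\partial(b)$.

To see this, use the Baues–Lemaire cylinder $B\langle W',W'',\overline W\rangle$, with $d\bar x=x'-x''-\partial(dx)$ and the analogous derivation $\partial$ [BL]. Replacing the generators $x''$ by $d\bar x$ is a triangular change of variables. It presents this algebra as $N$ with contractible pairs of generators adjoined, so the algebra is indeed a cylinder object. Gluing its ends to $N$ by $\mathrm{id}$ and $u$ gives (2).

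By (2), $\operatorname{MT}(fg)$ is finite. Moreover $\operatorname{MT}(fg)\simeq\operatorname{MT}(gf)$. Indeed, for any target $N'$, consider the space of tuples
$$(\alpha:A_0\to N',\quad\beta:A\to N',\quad\beta\simeq\alpha f,\quad\alpha\simeq\beta g).$$
Eliminating $\beta$ identifies it with $\operatorname{Map}_B(\operatorname{MT}(fg),N')$. Eliminating $\alpha$ identifies it with $\operatorname{Map}_B(\operatorname{MT}(gf),N')$. We conclude that $\operatorname{MT}(\mathrm{id}_A)$ is finite.

*Step 3: removing the extra generators.* For $u=\mathrm{id}_A$, the differential in (2) is linear in the barred generators. So
$$\operatorname{MT}(\mathrm{id}_A)=T_A(\Omega[1]),\qquad \Omega=\ker(A\otimes_BA\to A),$$
where $T_A$ denotes the tensor algebra. Here $\Omega$ is the semi-free bimodule with basis $x\otimes1-1\otimes x$, for $x$ in the basis of $U$.

The bimodule $\Omega$ is perfect because $A$ and $B$ are smooth. Its class is zero by hypothesis. By (F4), $\Omega[1]$ is homotopy equivalent to a finitely generated semi-free bimodule $\Omega_0$. Thus $T_A(\Omega_0)$ is finite. The algebra $T_A(\operatorname{Cone}(\mathrm{id}_{\Omega_0}))$ is a finite cell extension of $T_A(\Omega_0)$ and is quasi-isomorphic to $A$. So $A$ is finite. ∎

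### 3.2. Replacing a cell by two exceptional objects

Call $\pi:\mathcal C\to\mathcal B$ a *localization* if it identifies $\mathcal B$ with the idempotent completion of a Verdier quotient of $\mathcal C$. Equivalently, for every idempotent complete pretriangulated $\mathcal T$, the space of functors $\mathcal B\to\mathcal T$ is identified with the space of functors $\mathcal C\to\mathcal T$ that kill a specified set of objects [D, To].

**Lemma 3.2.** *Let $\mathcal C$ be saturated, and let $\pi:\mathcal C\to\operatorname{Perf}B$ be a localization whose essential image contains $B$. Let $B'=B\langle t\rangle$ with $dt=u\in B$. Then there are a stabilization $\mathcal C'$ of $\mathcal C$ and a localization $\mathcal C'\to\operatorname{Perf}B'$ whose essential image contains $B'$.*

*Proof.* View $u$ as a morphism $B\to B[|u|]$. Representing it by a roof gives a closed morphism $\tilde u:x\to y$ in $\mathcal C$ such that $\pi(\tilde u)$ is isomorphic to $u$ as an arrow.

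To a cofibrant model of $\mathcal C$, freely adjoin objects $e_1,e_2$, closed arrows $\alpha:e_1\to x$ and $\beta:y\to e_2$, and an arrow $h:e_1\to e_2$ with $dh=\beta\tilde u\alpha$. Let $\mathcal C'$ be the category of perfect modules over the result.

No new arrow enters $e_1$ or leaves $e_2$. Hence morphisms within $\mathcal C$ are unchanged and the $e_i$ are exceptional. For $c\in\mathcal C$,
$$\operatorname{RHom}(e_1,c)=\operatorname{RHom}(x,c),\qquad\operatorname{RHom}(c,e_2)=\operatorname{RHom}(c,y).$$
The complex $\operatorname{RHom}(e_1,e_2)$ is the cone of $\tilde u:K\to\operatorname{RHom}(x,y)$. Thus $\mathcal C'$ is proper, $\operatorname{Cone}\beta$ is exceptional, and
$$\mathcal C'=\langle e_1,\operatorname{Cone}\beta,\mathcal C\rangle .$$
By (F3), this is a stabilization.

Free adjunctions of this kind are homotopy pushouts. So a functor $\mathcal C'\to\mathcal T$ consists of a functor $G:\mathcal C\to\mathcal T$, arrows $\alpha':t_1\to Gx$ and $\beta':Gy\to t_2$, and a null-homotopy of $\beta'G(\tilde u)\alpha'$.

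Require this functor to kill $\ker\pi$, $\operatorname{Cone}\alpha$ and $\operatorname{Cone}\beta$. Then $\alpha'$ and $\beta'$ are equivalences, so the choices of $(t_1,\alpha')$ and $(t_2,\beta')$ form contractible spaces. What remains is a functor $\operatorname{Perf}B\to\mathcal T$ with a null-homotopy of the image of $u$. This is exactly a functor $\operatorname{Perf}B'\to\mathcal T$.

We obtain a localization $\mathcal C'\to\operatorname{Perf}B'$. On $\mathcal C$ it is $\pi$ followed by extension of scalars, so its essential image contains $B'$. ∎

### 3.3. End of the proof

Let $F:\mathcal A\to\mathcal C$ be a stable isometry. For a functor $H$ from a saturated category to $\mathcal A$, put $\gamma(H)=[HH^R]\in R(\mathcal A)$. This is additive under products of source categories, and $\gamma(F^L)\equiv1$.

We claim that every element of $\Theta(\mathcal A)$ equals $\gamma(H_1)$ for some $H_1:\mathcal E\to\mathcal A$, where $\mathcal E$ has a full exceptional collection. Let $W$ be a finite-dimensional graded vector space. Take the category generated by an exceptional pair with $\operatorname{RHom}(p_1,p_2)=W$. The standard resolution of its diagonal gives
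$$1=[\theta_{p_1,p_1}]+[\theta_{p_2,p_2}]-\chi(W)[\theta_{p_2,p_1}].$$
The functor $p_1\mapsto b$, $p_2\mapsto a$, $W\mapsto0$ therefore has
$$\gamma=[\theta_{b,b}]+[\theta_{a,a}]-\chi(W)[\theta_{a,b}].$$
Taking $a=b$ and $\chi(W)=3$ realizes $-[\theta_{a,a}]$. Combining this with $\chi(W)=\mp1$ realizes $\pm[\theta_{a,b}]$, which proves the claim. By adding a factor with $a=b$ and $\chi(W)=2$, we can also put a generator of $\mathcal A$ in the image without changing $\gamma$.

We thus obtain a stabilization $\mathcal C_1=\mathcal E\times\mathcal C$ and a functor $H:\mathcal C_1\to\mathcal A$ whose image generates, with $\gamma(H)=1$. Choose a generator $G$ of $\mathcal C_1$. Then $HG$ generates $\mathcal A$, and $H$ is extension of scalars along a morphism
$$B=\operatorname{REnd}(G)\longrightarrow A=\operatorname{REnd}(HG),$$
where we take $B$ cofibrant. The equality $\gamma(H)=1$ says that $[A\otimes_B^{\mathbf L}A]=[A]$.

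Apply Proposition 3.1, and then Lemma 3.2 once for each cell. This gives a stabilization $\mathcal C'$ of $\mathcal C$ and a localization $\pi:\mathcal C'\to\mathcal A$. Both categories are saturated, so $\pi$ has a right adjoint. The right adjoint of a localization is fully faithful.

Conversely, let $\Phi:\mathcal A\to\mathcal C'$ be an embedding in a stabilization, and let $\iota:\mathcal C\to\mathcal C'$ be the inclusion. The semiorthogonal decomposition gives $[\iota\iota^R]\equiv1$. Hence $F=\iota^R\Phi$ satisfies $[F^LF]\equiv[\Phi^L\Phi]=1$. ∎

## 4. Proof of Theorem C

Now $K=k(s)$. For $V\in\mathcal C$, let $\mathcal C[V]$ be obtained by freely adjoining an object $e$ and a closed arrow $e\to V$, and then taking perfect modules.

In any stabilization $\langle e,\mathcal C\rangle$, the module $\operatorname{RHom}(e,-)|_{\mathcal C}$ is corepresented by some $V\in\mathcal C$, by (F1). The resulting functor $\mathcal C[V]\to\langle e,\mathcal C\rangle$ is an equivalence. Also, an embedding $\mathcal C\subset\mathcal D$ extends to an embedding $\mathcal C[V]\subset\mathcal D[V]$.

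We may assume that our stabilization adds at least one object. The existence of $Y$ then follows by induction from the next proposition. The statement on Betti numbers follows by applying the virtual Poincaré polynomial.

**Proposition 4.1.** *Let $Z$ be a Tate fibre and $V\in D^b(Z)$. There are a rational Tate fibre $Z'$ and an integer $r$ such that $D^b(Z)[V]$ embeds in $D^b(Z')$ and $[Z']-\mathbb L^r[Z]\in\mathbb Z[\mathbb L]$.*

*Proof.* Let $Z$ be the generic fibre of $f:P\to\mathbb P^1$, with $P$ of Tate type. Spread $V$ out over an open subset of $\mathbb P^1$ and extend it to an object $\mathcal V\in D^b(P)$. Projective bundles below parametrize quotients.

*Step 1. There are a tower of projective bundles $t:T\to P$ and a shifted line bundle $\mathcal L$ on $T$ with $t_*\mathcal L\simeq\mathcal V$.*

Represent $\mathcal V$ by a complex of vector bundles $V^a\to\dots\to V^b$. If $b>a$, pull it back to $P\times\mathbb P^1$. Add the summand $V^b\boxtimes\mathcal O(-1)^{\oplus2}$ in degree $b-1$, mapping onto $V^b\boxtimes\mathcal O$. The direct image on $P$ is still $\mathcal V$. The last differential is now surjective, so we can shorten the complex by taking its kernel.

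Repeating this gives a shifted vector bundle $\mathcal W[-a]$ on some $P\times(\mathbb P^1)^d$ with direct image $\mathcal V$. We can ensure $\mathcal W\neq0$ by using one more factor $\mathbb P^1$ and adding $\mathcal O(-1)$. Take $T=\mathbb P(\mathcal W)$ and $\mathcal L=\mathcal O(1)[-a]$. Since $T$ is rational, $\mathcal L$ is exceptional.

*Step 2. We extend $\mathcal V$ to an exceptional object on a larger variety.*

Embed $T$ in $\mathbb P^r$, with $r\ge\dim T+2$, and choose a point $o\notin T$. Using $t$, embed $T$ in $P\times\mathbb P^r$. Let $Q$ be the blow-up of $P\times\mathbb P^r$ along $T$. It is of Tate type. The projection $q:Q\to P$ has the section $\sigma$ given by $P\times\{o\}$, which misses the exceptional divisor.

Let $e_1\in D^b(Q)$ be obtained by pulling $\mathcal L$ back to the exceptional divisor and pushing it forward to $Q$. By the blow-up formula [O1], $e_1$ is exceptional and $\operatorname{RHom}(e_1,q^*-)=0$. Also $q_*e_1=\mathcal V$ and $\sigma^*e_1=0$. Complete the counit to a triangle
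$$e_0\longrightarrow q^*\mathcal V\longrightarrow e_1 .$$
Then $q_*e_0=0$, so
$$\operatorname{RHom}(e_0,e_0)=\operatorname{RHom}(e_1[-1],e_0)=\operatorname{RHom}(e_1,e_1)=k.$$
Thus $e_0$ is exceptional, and $\sigma^*e_0=\mathcal V$.

*Step 3. The Cayley trick.*

The image of $(\sigma,f):P\to Q\times\mathbb P^1$ is the zero scheme of a regular section of the rank $r+1$ bundle
$$\mathcal G=\bigl(q^*f^*\mathcal O(1)\boxtimes\mathcal O(1)\bigr)\oplus\mathcal O_{\mathbb P^r}(1)^{\oplus r}.$$
Let $P'\subset\mathbb P(\mathcal G)$ be the zero divisor of the induced section of $\mathcal O(1)$. Locally it has equation $\sum x_iy_i=0$, where the $x_i$ are part of a coordinate system on the base and the $y_i$ are homogeneous fibre coordinates. So $P'$ is smooth.

It is a $\mathbb P^r$-bundle over $P$, and a Zariski locally trivial $\mathbb P^{r-1}$-bundle over the complement of $P$ in $Q\times\mathbb P^1$. Hence $P'$ is of Tate type.

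Let $Z'$ be the generic fibre of $P'\to\mathbb P^1$. It is given by the same construction for $Z\subset Q_K$. In particular, it is rational and
$$[Z']=[Q_K][\mathbb P^{r-1}]+\mathbb L^r[Z].$$

*Step 4. The embedding.*

Let $g:Z'\to Q_K$ be the projection. Put $D=g^{-1}(Z)$, with inclusion $i:D\to Z'$ and $\mathbb P^r$-bundle map $p:D\to Z$. The functor
$$\Psi=i_*p^*:D^b(Z)\to D^b(Z')$$
is fully faithful [O3, Proposition 2.10]. Indeed, the normal bundle of $D$ is $N=\ker(p^*\mathcal G\to\mathcal O(1))=\Omega_p(1)$, and $p_*\Lambda^jN=0$ for $1\le j\le r$ by Bott's formula.

Put $e=g^*(e_0)_K$. It is exceptional because $g_*\mathcal O=\mathcal O$. We have $i^*e=p^*V$, and therefore
$$p_*i^!e=V\otimes p_*(\det N)[-r]=0 .$$
For $z\in D^b(Z)$, this gives
$$\operatorname{RHom}(\Psi z,e)=0,\qquad\operatorname{RHom}(e,\Psi z)=\operatorname{RHom}(p^*V,p^*z)=\operatorname{RHom}(V,z).$$
The second identification is induced by the unit $e\to i_*i^*e=\Psi V$. So $\Psi$ and this arrow define a functor $D^b(Z)[V]\to D^b(Z')$. It is fully faithful on generators, hence fully faithful. ∎

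## 5. Constructing stable isometries

**Lemma 5.1.** *Let $Z_0,Z$ be smooth projective varieties, $\Gamma$ a projective scheme, and $\Psi:\operatorname{Perf}(Z_0\times\Gamma)\to D^b(Z)$ a fully faithful functor. Let $\mathcal A$ be saturated. Given finitely many functors $F_i:\mathcal A\to D^b(Z_0)$ and objects $u_i\in\operatorname{Perf}\Gamma$, put $F(a)=\bigoplus_i\Psi(F_i(a)\boxtimes u_i)$. Then*
$$[F^LF]=\sum_{i,j}\chi(u_i,u_j)\,[F_j^LF_i].$$

*Proof.* The Künneth formula gives an isomorphism of bimodules
$$\operatorname{RHom}(Fa,Fb)=\bigoplus_{i,j}\operatorname{RHom}(F_ia,F_jb)\otimes\operatorname{RHom}(u_i,u_j).$$
Thus $F^LF=\bigoplus_{i,j}F_j^LF_i\otimes\operatorname{RHom}(u_i,u_j)^*$. ∎

The next lemma is an integral version of the observation at the end of Section 2.

**Lemma 5.2.** *For every integer $n\times n$ matrix $(g_{ij})$, there are $m$ and $u_1,\dots,u_n\in D^b(\mathbb P^m)$ with $\chi(u_i,u_j)=g_{ij}$.*

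*Proof.* Choose odd primes $q_0,q$ with $2n\le q_0<q$. Put $l=q_0q$ and $m=2l-1$. Write
$$\Lambda=K_0(\mathbb P^m)=\mathbb Z[y]/(y^{2l}),\qquad y=[\mathcal O(1)]-1 .$$
The Euler form on $\Lambda$ is unimodular. Duality sends $y$ to $-y/(1+y)$, so the direct summand $U=y^l\Lambda$ is totally isotropic. Hence $\chi$ induces a perfect pairing $\Lambda/U\times U\to\mathbb Z$. With $z=(1+y)^{2l}$, Serre duality reads $\chi(w,v)=-\chi(zv,w)$.

Put $v_i=y^{(i-1)(q+1)}$. Since $2l$ is squarefree, the order of vanishing of $z-1$ at $y=0$ modulo a prime $p$ is $p$ if $p\mid2l$, and $1$ otherwise. It always lies between $1$ and $q$.

So, modulo any prime, the $2n$ elements $v_i$ and $(z-1)v_i$ have distinct orders of vanishing, all less than $n(q+1)\le l$. They are therefore linearly independent in $\Lambda/U$ modulo every prime. Consequently the $v_i$ and $zv_i$ form part of a basis of $\Lambda/U$.

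We can thus choose $w_j\in U$ with
$$\chi(v_i,w_j)=g_{ij}-\chi(v_i,v_j),\qquad\chi(zv_i,w_j)=0\qquad\text{for all }i,j.$$
The second condition says that $\chi(w_j,v_i)=0$. Any objects $u_i$ with classes $v_i+w_i$ have the required pairings. ∎

Let $I(\mathcal A,Z_0)\subset R(\mathcal A)$ be spanned by $\Theta(\mathcal A)$ and the classes of endofunctors that factor through $D^b(Z_0)$. It is a two-sided ideal.

**Proposition 5.3.** *If $1\in I(\mathcal A,Z_0)$, there is a stable isometry $\mathcal A\to D^b(Z_0\times\mathbb P^m)$ for some $m$.*

*Proof.* Every functor $D^b(Z_0)\to\mathcal A$ is a left adjoint. So the hypothesis gives $1\equiv\sum g_{ij}[F_j^LF_i]$ for some functors $F_i:\mathcal A\to D^b(Z_0)$ and integers $g_{ij}$. Apply Lemmas 5.2 and 5.1 with $\Psi=\mathrm{id}$. ∎

**Corollary 5.4.** *A saturated category $\mathcal A$ embeds in the derived category of a smooth projective variety if and only if there are a smooth projective $Z_0$ and functors $F:\mathcal A\to D^b(Z_0)$, $G:D^b(Z_0)\to\mathcal A$ with $[GF]=1$ in $R(\mathcal A)$.*

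*Proof.* An embedding and its left adjoint satisfy the condition. Conversely, Proposition 5.3 and Theorem B embed $\mathcal A$ in a stabilization of $D^b(Z_0\times\mathbb P^m)$. By the main theorem of [O4], admissible subcategories of derived categories of smooth projective varieties are closed under gluing along perfect bimodules. So this stabilization is such a subcategory. ∎

Thus Orlov's question whether every saturated category is geometric [O4, Question 4.4] depends only on integral noncommutative motives.

## 6. Proof of Theorem A

Regard $C$ and $E$ as curves over $K=k(s)$. By Theorems B and C, it suffices in each case to find a stable isometry $D^b(X)\to D^b(Z)$, where $Z$ is a Tate fibre with suitable odd Betti numbers. We then extend scalars along $K\subset\mathbb C$. This preserves full faithfulness, which can be checked on a generator.

### 6.1. Part 1

The curve $C$ is smooth of genus $3$, since the member $s=0$ of the pencil is smooth. Permutations and sign changes of the coordinates give an action of $\mathfrak S_4=V_4\rtimes\mathfrak S_3$. Let $\tau$ exchange $x$ and $y$, and let $\rho$ permute the coordinates cyclically.

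The involution $\tau$ has four fixed points on $C$, all on the line $x=y$. The element $\rho$ has two, namely $(1:\omega:\omega^2)$ and $(1:\omega^2:\omega)$, where $\omega$ is a primitive cube root of unity. In particular $C(K)\neq\emptyset$. By Riemann–Hurwitz, the curves
$$E_1=C/\langle\tau\rangle,\qquad E_2=C/\langle\rho\rangle$$
have genus one. The quotient $C/V_4$ is a conic in the coordinates $x^2,y^2,z^2$.

**The Tate fibre.** As an extension of $k$, the function field of $C$ is $k(\mathbb P^2)$. By Castelnuovo's theorem, the function fields of $E_1$ and $E_2$ are also rational over $k$. Resolving the rational function $s$, we realize $E_i$ as the generic fibre of a morphism $f_i:S_i\to\mathbb P^1$, where $S_i$ is an iterated blow-up of $\mathbb P^2$ at points.

Start with two disjoint planes in $\mathbb P^2\times\mathbb P^1$, and blow up the corresponding points on their successive strict transforms. This gives a threefold $N$ of Tate type containing $S_1$ and $S_2$ as disjoint divisors.

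Blow up $N\times\mathbb P^1$ along the graphs of $f_1$ and $f_2$. The result is of Tate type, and its generic fibre is
$$Z_0=\operatorname{Bl}_{E_1\sqcup E_2}N_K .$$
The only nonzero odd Betti number of $Z_0$ is $b_3=4$. So each $Z_0\times\mathbb P^m$ is a Tate fibre with all odd Betti numbers at most $4$. By Proposition 5.3, it remains to show that $I=I(D^b(C),Z_0)$ contains $1$.

**The action on the Jacobian.** Let $J$ be the Jacobian of $C$. The action of kernels on classes of rank and degree zero gives a ring homomorphism
$$\lambda:K_0(C\times C)\to\operatorname{End}(J(\overline K)).$$
Let $\pi_i:C\to E_i$ be the quotient maps. Each $D^b(E_i)$ is admissible in $D^b(Z_0)$, so $[\pi_i^*\pi_{i*}]\in I$. These two classes act as $1+\tau$ and $1+\rho+\rho^2$. The element $\sum_{v\in V_4}v$ acts as zero, because $C/V_4$ has genus zero.

These three elements generate the unit two-sided ideal of $\mathbb Z[\mathfrak S_4]$. Indeed, in the quotient ring every transposition equals $-1$, so every even permutation equals $1$. The other two relations become $3=0$ and $4=0$. Hence there is $\kappa\in I$ with $\lambda(\kappa)=1$.

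**Lifting the identity.** Since $\lambda(\kappa-1)=0$, the restrictions of $\det(\kappa-1)$ to the geometric fibres $\{p\}\times C$ are all isomorphic. As $C(K)\ne\emptyset$, the seesaw principle shows that this determinant is an exterior product of line bundles. Subtracting an element of $\Theta(D^b(C))\subset I$, we may therefore assume that $\delta=\kappa-1$ has rank zero and trivial determinant.

On the smooth surface $C\times C$, such a class is a combination of structure sheaves of closed points. The convolution of two such sheaves has class zero. It is a derived tensor product over the middle copy of $C$ of two modules killed by maximal ideals, so its $\operatorname{Tor}_0$ and $\operatorname{Tor}_1$ are isomorphic and cancel.

Thus $\delta^2=0$, and $1=\kappa(1-\delta)\in I$. This proves part 1.

### 6.2. Part 2

The total space $S\subset\mathbb P^2\times\mathbb P^1$ of the pencil defining $E$ is the blow-up of $\mathbb P^2$ at nine distinct points. So $E\times\mathbb P^m$ is a Tate fibre, with total space $S\times\mathbb P^m$. Its odd Betti numbers are at most $2$.

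Put $W=(\mathbb P^1)^n$. Let $w_i$ run through the line bundles $\mathcal O(\epsilon_1,\dots,\epsilon_n)$ with all $\epsilon_j\in\{0,1\}$, and put $g_{ij}=\chi(w_i,w_j)$. Choose objects $w_i'$ with $\chi(w_i',w_j)=\delta_{ij}$. Then $[w_i]=\sum_jg_{ij}[w'_j]$.

The $w_i$ form a full exceptional collection, so $K_0(W\times W)=\operatorname{End}K_0(W)$. In this ring,
$$1=\sum_i[\theta_{w_i',w_i}]=\sum_{i,j}g_{ij}[\theta_{w_i',w_j'}].$$
Let $F_i:D^b(X_n)\to D^b(E)$ be right adjoint to $a\mapsto a\boxtimes w_i'$. Then $F_j^LF_i=\mathrm{id}_E\boxtimes\theta_{w_i',w_j'}$, and hence
$$1=\sum_{i,j}g_{ij}[F_j^LF_i]\quad\text{in }K_0(X_n\times X_n). \tag{3}$$
Proposition 5.3 now proves part 2.

### 6.3. Part 3

We use (3) again, but realize the matrix $g$ on a curve.

**The curve.** The matrix $g$ is the identity modulo $2$. It is therefore the sum of a symmetric integer matrix and an alternating integer matrix. A symmetric integer matrix is a sum of matrices $\pm(r_ir_j)$, and an alternating one is a sum of matrices $(r_id_j-d_ir_j)$, with integer vectors $r,d$.

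Consider a connected nodal curve with components $\mathbb P^1$ whose dual graph is a vertex, a triangle, or the complete graph on four vertices minus an edge. Then $\epsilon=\chi(\mathcal O)$ is $1$, $0$ or $-1$, respectively. For a smooth point $p$, the classes $r_i[\mathcal O]+d_i[\mathcal O_p]$ have Euler matrix
$$(\epsilon\,r_ir_j+r_id_j-d_ir_j).$$
Hence some disjoint union $\Gamma$ of such curves carries perfect complexes $u_i$ with $\chi(u_i,u_j)=g_{ij}$.

We can realize $\Gamma$ as a simple normal crossing divisor on a rational surface $\Sigma$ over $k$. Take one general line in $\mathbb P^2$ for each irreducible component $\Gamma_a$, and blow up the unwanted intersection points.

**The Tate fibre.** Let $Z$ be obtained from $(\mathbb P^2\times\Sigma)_K$ by successively blowing up the strict transforms of the surfaces $E\times\Gamma_a$. Each centre is a divisor in the strict transform of $E\times\Sigma$, which remains isomorphic to $E\times\Sigma$. So each centre is isomorphic to $E\times\mathbb P^1$. The odd cohomology of $Z$ therefore lies in degrees $3$ and $5$.

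Performing the same blow-ups on $\mathbb P^2\times\mathbb P^1\times\Sigma$, with centres $S\times\Gamma_a$, shows that $Z$ is a Tate fibre.

**The functor.** Let $Z^\flat$ be the blow-up of $(\mathbb P^2\times\Sigma)_K$ along the local complete intersection $E\times\Gamma$. Write $j:D\to Z^\flat$ for its exceptional divisor. Then $p:D\to E\times\Gamma$ is a $\mathbb P^1$-bundle and $\mathcal O_D(D)=\mathcal O_p(-1)$. The triangle
$$G(-D)[1]\to j^*j_*G\to G$$
and the vanishing $p_*\mathcal O_p(-1)=0$ show that $j_*p^*:\operatorname{Perf}(E\times\Gamma)\to\operatorname{Perf}(Z^\flat)$ is fully faithful.

Near a node, the ideal of $E\times\Gamma$ is $(\varphi,xy)$, where $\varphi$ defines $E$. Blow up $(\varphi,x)$. On the chart $x=\varphi x'$, the ideal becomes $(\varphi)$. On the chart $\varphi=x\varphi'$, it becomes $x\cdot(\varphi',y)$, and $(\varphi',y)$ defines the other centre. Thus the ideal becomes invertible on $Z$, which gives a birational morphism $Z\to Z^\flat$.

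The singularities of $Z^\flat$ have local equation $\varphi v=xy$ and are rational. So pullback $\operatorname{Perf}(Z^\flat)\to D^b(Z)$ is fully faithful. Composing, we get a fully faithful functor $\Psi:\operatorname{Perf}(E\times\Gamma)\to D^b(Z)$.

Lemma 5.1 and (3) now give a stable isometry $D^b(X_n)\to D^b(Z)$. The resulting $Y$ has odd cohomology exactly in degrees $3+2c$ and $5+2c$. By Poincaré duality these are $\dim Y\pm1$. This completes the proof of Theorem A. ∎

**Remark.** Each $Y$ and each kernel constructed above spreads out over a nonempty open subset of $\mathbb P^1_k$. After shrinking this subset, smoothness, rationality and full faithfulness hold in every fibre. So each example exists for all but finitely many $s\in\mathbb C$, and the conjecture also fails over $\overline{\mathbb Q}$.
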